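\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\A{{\mathcal A}}
\def\J{{\mathcal J}}
\def\W{{\mathcal W}}
\def\eps{\varepsilon}

\begin{document}

\title[Critical stochastic Keller-Segel]{The 2-D stochastic Keller-Segel particle model at the critical mass: profile, scale and lifetime.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At the critical mass, the 2-D Keller-Segel equation has global solutions, whereas the associated system of $N$ particles, without cut-off, collapses in finite time. We describe the particles over their whole life. Uniformly from any diverging time up to the collapse, their centered empirical measure is close to a stationary state of the equation, of squared width $V_t/\log t$, where $V_t$ is the empirical variance. The particles thus follow the infinite time blow-up of the equation as long as $t\ll N$. On the time scale $N$ they converge to a stationary state whose scale is driven by a squared Bessel process. The result covers every sequence of sensitivities tending to the critical one, and yields the asymptotic law of the explosion time.
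\end{abstract}

\section{\bf Introduction and main results.}

In the plane, the parabolic-elliptic Keller-Segel model of chemotaxis is the equation
\begin{equation}\label{eqKS}
\partial_t\rho_t=\Delta\rho_t+\chi\,\nabla\cdot\big((K*\rho_t)\rho_t\big),\qquad K(x)=\frac{x}{|x|^2},
\end{equation}
for a probability density $\rho_t$. If $\rho_0$ has variance $v_0$, then $\rho_t$ has variance $v_0+(4-\chi)t$. The value $\chi=4$, which is the mass $8\pi$ of the P.D.E. literature, separates global existence from blow-up \cite{BDP}. For $\chi=4$ the equation has the stationary states, or \emph{bubbles},
$$U_v(dx)=\frac{v}{\pi\,(v+|x|^2)^2}\,dx,\qquad v>0 .$$
We also put $U_0=\delta_0$. Bubbles have infinite variance, and a solution with finite variance concentrates in infinite time \cite{BCM}. The rate was predicted in \cite{CS}, obtained for well prepared data in \cite{GM,DdP}, and recently established in general by Buseghin and Collot.

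\begin{theorem}[\cite{BC}]\label{thmBC}
Let $\chi=4$ and let $\rho_0$ be centered, with variance $v_0<\infty$. There are $x(t)\to0$ and $v(t)\sim v_0/\log t$ such that $\|\rho_t-U_{v(t)}(\cdot-x(t))\|_{L^1}\to0$ as $t\to\infty$.
\end{theorem}

The microscopic model behind \eqref{eqKS} is the system
\begin{equation}\label{eqsys}
dX^i_t=\sqrt2\,dB^i_t-\frac\chi N\sum_{j\neq i}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt,\qquad i=1,\dots,N,
\end{equation}
driven by independent planar Brownian motions. Cattiaux and P\'ed\`eches \cite{CP} and Fournier and Jourdain \cite{FJ} constructed it below the critical value. They showed that its empirical variance is, after a linear time change, a squared Bessel process of dimension
$$\delta_N=\tfrac12(N-1)(4-\chi).$$
As pointed out in \cite{CP}, this leads to a discrepancy at $\chi=4$: the particles collapse and the solution of \eqref{eqKS} does not. That the variance stays random at the critical mass, on the time scale $N$, had been noticed informally by Fatkullin \cite{Fat}.

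The goal of this paper is to describe how the system passes from one behavior to the other.
\medskip

For fixed $N$ the model is now well understood. Fournier and Tardy \cite{FT} built it for every $\chi$ up to its explosion time and analyzed its collisions, and Tardy \cite{T2} gave a pathwise formulation with uniqueness in law. We call their process the \emph{Keller-Segel process}. For $N\to\infty$, Bresch, Jabin and Wang \cite{BJW} obtained quantitative estimates on the torus for $\chi<4$. For $\chi=4$, Tardy \cite{T1} proved that on bounded time intervals the empirical measure converges, along subsequences, to weak solutions of \eqref{eqKS}. To our knowledge, the shape of the critical cloud of particles was unknown on every diverging time scale. The proof of Theorem \ref{thmBC} rests on pointwise bounds and on a linearized analysis, which are not available for an empirical measure.
\medskip

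We let $\chi=\chi_N$ depend on $N$, and write $\zeta_N$ for the lifetime. Let $S_t=\frac1N\sum_iX^i_t$ be the center of mass, and
$$\mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t-S_t},\qquad V^N_t=\int|x|^2\,\mu^N_t(dx).$$
We denote by $\mu^{[\ell]}$ the image of a measure $\mu$ by $x\mapsto x/\sqrt\ell$, and by $\W_p$ the Wasserstein distance of order $p$. Our only assumptions are
\begin{equation}\label{hyp}
\chi_N\to4,\qquad \W_2(\mu^N_0,\mu_0)\to0\ \text{ in probability},
\end{equation}
for some probability measure $\mu_0$ with variance $v_0<\infty$. This allows i.i.d. as well as deterministic initial positions. The variance changes on the time scale
$$T_N=\min\big(N,\ |\chi_N-4|^{-1}\big).$$
Here is the main result. Solutions are meant in the sense of Definition \ref{defsol}, which covers all weak solutions of \eqref{eqsys} and the Keller-Segel process. A supremum over the empty set is $0$.

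\begin{theorem}\label{thmmain}
Assume \eqref{hyp}. For every $p\in[1,2)$, every $A>0$ and every sequence $t_N\to\infty$,
\begin{equation}\label{eqmain}
\sup_{t_N\le t<\zeta_N\wedge AT_N}\ \W_p\Big((\mu^N_t)^{[1/\log t]},\,U_{V^N_t}\Big)\longrightarrow0\quad\text{in probability}.
\end{equation}
\end{theorem}

In other words $\mu^N_t\approx U_{V^N_t/\log t}$, with an error which is small compared with $(\log t)^{-1/2}$. Since the law of $V^N$ is explicit, this determines the large time behavior of the system.

\begin{theorem}\label{thmcor}
Assume \eqref{hyp} with $v_0>0$. Consider the Keller-Segel process, started from distinct positions, and put $\mu^N_t=\delta_0$ for $t\ge\zeta_N$. Let $p\in[1,2)$ and $t_N\to\infty$. Then,
\begin{itemize}
\item if $\chi_N\ge4$, \eqref{eqmain} holds with the supremum taken over all $t\in[t_N,\zeta_N)$;
\item if $\delta_N\to\delta\in\R$, the process $\big((\mu^N_{Ns/2})^{[1/\log N]}\big)_{s>0}$ converges in law to $(U_{Z_s})_{s>0}$, locally uniformly in $s$ for $\W_p$. Here $Z$ is the squared Bessel process of dimension $\delta$ started from $v_0$, absorbed at $0$ if $\delta\le0$;
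\item if $\chi_N\ge4$ and $\delta_N\to\delta\in(-\infty,0]$, then $\zeta_N/N$ converges in law to $v_0/(4\Gamma)$, where $\Gamma$ is a Gamma variable of parameter $1-\delta/2$. If $\delta_N\to-\infty$, then $(\chi_N-4)\zeta_N\to v_0$ in probability;
\item if $\chi_N=4$ and $\rho$ is as in Theorem \ref{thmBC}, then $\sqrt{\log t}\;\W_p(\mu^N_t,\rho_t)\to0$ in probability, uniformly on $[t_N,t'_N]$, whenever $t'_N=o(N)$. At $t=Ns/2$ this quantity converges in law to $\W_p(U_{Z_s},U_{v_0})$, which is almost surely positive.
\end{itemize}
\end{theorem}

So, at the critical mass, $N$ is the exact time horizon of the mean field description of the cluster. The cluster shrinks like the solution of \eqref{eqKS} until its width is of order $(\log N)^{-1/2}$. From then on it keeps its shape, and its width diffuses until it hits $0$. The exponent $p=2$ is excluded because $U_v$ has infinite variance. The third item is immediate from \cite{FT} when $\delta_N>-2$. Otherwise a strict subset of the particles causes the explosion, and one has to show that this does not happen early. We obtain no rate of convergence.
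\medskip

The proof has three parts. In Section \ref{secsys} we test the system against Gaussian truncations of $|x|^2$. An algebraic identity, special to $\chi=4$, turns It\^o's formula into a Volterra equation with a nonnegative unknown, valid at all times and scales. In Section \ref{seclim} we study the limits obtained by zooming in on the cluster. In Section \ref{secscale} we invert the Volterra equation and identify the scale.

Several tools are borrowed. Symmetrized weak formulations, local second moments and $\eps$-regularity are classical for \eqref{eqKS}, see \cite{Suz}, and so are diagonal defects \cite{DS}. A nonlocal equation for the scale, with kernel $1/(t-s)$, appears in the construction of \cite{DdP}. The free energy is used to produce a bubble in \cite{BC}. Deriving a bound from a rigidity statement by rescaling goes back to \cite{GS}. We do not use Theorem \ref{thmBC}; see Remark \ref{rempde}.

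\section{\bf Study of the system \eqref{eqsys}.}\label{secsys}

We first recall two facts on the squared Bessel process $dZ_s=2\sqrt{Z_s}\,d\beta_s+\delta\,ds$, $Z_0=z$, where $\beta$ is a real Brownian motion and $Z$ is absorbed at $0$ if $\delta\le0$ (see \cite[Chapter XI]{RY} and \cite{GY}). Its law depends continuously on $(z,\delta)$. If $\delta\le0$, its hitting time of $0$ has the law of $z/(2\Gamma)$, with $\Gamma$ a Gamma variable of parameter $1-\delta/2$.

\subsection{It\^o's formula.} For $\varphi$ smooth with bounded Hessian and $x\ne y$, set
$$j_\varphi(x,y)=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2},\qquad h_\varphi(x,y)=\frac{\Delta\varphi(x)+\Delta\varphi(y)}2-2j_\varphi(x,y),$$
and put $j_\varphi=h_\varphi=0$ on the diagonal. Note that $|h_\varphi|\le4\|D^2\varphi\|_\infty$ and $h_{|x|^2}=0$. Define
$$\A(\mu,\varphi)=\iint h_\varphi\,d\mu\,d\mu,\qquad \J(\mu,\varphi)=\frac12\iint j_\varphi\,d\mu\,d\mu .$$
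We drop the index $N$ when no confusion can arise.

\begin{definition}\label{defsol}
A solution of \eqref{eqsys} is a continuous adapted process $X$, defined up to a stopping time $\zeta$, such that for all $\varphi$ as above and $t<\zeta$,
\begin{equation}\label{ito}
\<\mu_t,\varphi\>=\<\mu_0,\varphi\>+\int_0^t\big[\A(\mu_s,\varphi)+(4-\chi)\J(\mu_s,\varphi)\big]ds+M_t(\varphi),
\end{equation}
where $dM_t(\varphi)=\frac{\sqrt2}N\sum_i\big(\nabla\varphi(X^i_t-S_t)-\<\mu_t,\nabla\varphi\>\big)\cdot dB^i_t$. We also require the particles to be distinct for almost every $t$.
\end{definition}

For a weak solution, \eqref{ito} is It\^o's formula with the interaction term symmetrized. By subdividing the time interval, \eqref{ito} extends to test functions depending smoothly on time. The bracket satisfies
\begin{equation}\label{bracket}
d\<M(\varphi)\>_t\le\frac2N\,\<\mu_t,|\nabla\varphi|^2\>\,dt .
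\end{equation}
For $\varphi=|x|^2$, the process $V$ has drift $(4-\chi)(1-1/N)$ and bracket $8V_t\,dt/N$. Hence $V_{Ns/2}$ is a squared Bessel process of dimension $\delta_N$ until the lifetime.

\begin{remark}
The Keller-Segel process is a solution. With $\theta=\chi/2$ and time doubled, it is the diffusion of \cite[Proposition 2]{FT}. It is associated with the form $\int|\nabla u|^2\,m\,dx$, where $m=\prod_{i<j}|x^i-x^j|^{-\chi/N}$, on the set $\mathcal X$ of configurations with no cluster of $k_0=\lceil4N/\chi\rceil$ particles. The weight $m$ is locally integrable on $\mathcal X$.

Let $u(x)=\frac1N\sum_i\varphi(x^i-\frac1N\sum_jx^j)$, and let $Lu$ be the bounded function $\A+(4-\chi)\J$. Then $\int\nabla u\cdot\nabla f\,m=-\int f\,Lu\,m$ for $f\in C_c^\infty(\mathcal X)$. To see this, replace $|x^i-x^j|^2$ by $|x^i-x^j|^2+\eps$ in $m$, integrate by parts, symmetrize, and use dominated convergence. Fukushima's decomposition and the chain rule \cite[Sections 5.5 and 5.6]{FOT} give \eqref{ito} for quasi every starting point. The formula extends to every starting point without collision, because the process solves \eqref{eqsys} until its first collision and has a density at positive times \cite{FT}. \hfill$\diamondsuit$
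\end{remark}

\subsection{Reduction of the drift term.} For $a>0$ let
$$\psi_a(x)=4a\big(1-e^{-|x|^2/4a}\big).$$
This function is increasing and concave in $a$, and $0\le\psi_a\le\min(|x|^2,4a)$. For $x\ne y$ let $d(x,y)$ be the distance from the origin to the line through $x$ and $y$, and put $d(x,x)^2=|x|^2/2$. Define
$$q(\mu)=2\iint d(x,y)^2\,\mu(dx)\mu(dy),\qquad\Lambda(\mu)=\<\mu,|x|^{3/2}\>^{4/3}.$$
Since $d(x,y)\le\min(|x|,|y|)$, we have $0\le q(\mu)\le2\Lambda(\mu)\le2\<\mu,|x|^2\>$.

\begin{lemma}\label{lemdrift}
If $\mu$ is a centered probability measure with $\Lambda(\mu)<\infty$, then for all $a>0$,
$$\Big|\A(\mu,\psi_a)-\partial_a\<\mu,\psi_a\>+\frac{q(\mu)}a\Big|\le2\Big(\frac{\Lambda(\mu)}a\Big)^{3/2}.$$
\end{lemma}

\begin{proof}
By scaling we may take $a=1/4$, and the right hand side is then $16\Lambda^{3/2}$. Write $u=|x|^2$, $v=|y|^2$ and $\gamma(u,v)=\int_0^1e^{-ru-(1-r)v}dr$, so that $e^{-u}-e^{-v}=-\gamma\,(u-v)$. A direct computation gives, for $x\neq y$,
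$$h_{\psi_a}=-2ue^{-u}-2ve^{-v}+2\gamma\,\frac{(u-v)^2}{|x-y|^2},\qquad \frac{(u-v)^2}{|x-y|^2}=|x+y|^2-4d^2 .$$
The last equality is Lagrange's identity for the vectors $x+y$ and $x-y$. Since $\partial_a\psi_a(x)=4(1-e^{-u}-ue^{-u})$, we get
$$h_{\psi_a}-\frac{\partial_a\psi_a(x)+\partial_a\psi_a(y)}2+8d^2=2b+4\gamma\,x\cdot y+8(1-\gamma)d^2,$$
where $b=u\,[\gamma(u,v)-\gamma(u,0)]+v\,[\gamma(u,v)-\gamma(0,v)]$. By the choice of $d(x,x)$, this also holds on the diagonal. The integral of the left hand side is the quantity to be bounded.

We have $0\le\gamma(u,0)-\gamma(u,v)\le\gamma(u,0)\min(1,v)$ and $u\gamma(u,0)\le\min(1,u)$. Hence $|b|\le2(uv)^{3/4}$. Next, $(1-\gamma)d^2\le\max(u,v)^{1/2}\min(u,v)\le(uv)^{3/4}$. Finally, as $\mu$ is centered,
$$\iint\gamma\,x\cdot y\,d\mu\,d\mu=\int_0^1m(r)\cdot m(1-r)\,dr,\qquad m(r)=\int x\,(e^{-ru}-1)\,\mu(dx),$$
and $|m(r)|\le\int|x|\min(1,u)\,d\mu\le\Lambda^{3/4}$. Since $\iint(uv)^{3/4}d\mu\,d\mu=\Lambda^{3/2}$, the three terms add up to at most $16\Lambda^{3/2}$.
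\end{proof}

For a bubble, $\A(U_v,\psi_a)=0$ by stationarity. Moreover, as $a\to\infty$,
$$a\,\partial_a\<U_v,\psi_a\>\to v\int_0^\infty(1-e^{-r}-re^{-r})\,r^{-2}\,dr=v .$$
The lemma thus gives $q(U_v)=v$, so that $q$ measures the squared width of the cluster.

\subsection{A Volterra equation.} Let $(\mu_t)_{0\le t<\zeta}$ be any weakly continuous path of centered probability measures with bounded variances $V_t$. Write $q_t=q(\mu_t)$, $\Lambda_t=\Lambda(\mu_t)$ and $w(t,a)=\<\mu_t,\psi_a\>$. The defect of the path from the critical equation is measured by
\begin{align*}
D(s,t;\varphi)&=\<\mu_t-\mu_s,\varphi\>-\int_s^t\A(\mu_r,\varphi)\,dr,\\
H(t,\theta)&=w(t,\theta-t)-w(0,\theta)-\int_0^t\big[\A(\mu_s,\psi_{\theta-s})-\partial_aw(s,\theta-s)\big]ds,\qquad t<\theta .
\end{align*}
Take $\theta=t+a$ and apply Lemma \ref{lemdrift}. We obtain, for all $a>0$ and $t<\zeta$,
\begin{equation}\label{volterra}
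w(t,a)+\int_0^t\frac{q_{t-r}}{a+r}\,dr=G_a(t)+E_a(t),
\end{equation}
where
$$G_a(t)=w(0,t+a)+H(t,t+a),\qquad|E_a(t)|\le2\int_0^t\Big(\frac{\Lambda_{t-r}}{a+r}\Big)^{3/2}dr .$$
The next definition lists all that will be used about the particles.

\begin{definition}\label{defadm}
A sequence of such paths $(\mu^n_t)_{0\le t<\zeta_n}$ is admissible if there are $T_n\ge\zeta_n$ with $T_n\to\infty$, and a constant $C_0$, such that
\begin{itemize}
\item[(A1)] $\mu^n_0$ converges for $\W_2$, and $V^n_t\le C_0$;
\item[(A2)] $|H^n(t,\theta)-H^n(t',\theta')|\le C_0\big((|t-t'|+|\theta-\theta'|)/T_n\big)^{1/3}$ for $\theta,\theta'\le2T_n$;
\item[(A3)] $|D^n(s,t;\varphi)|\le T_n^{-1/4}\|\varphi\|_{W^{5,1}}$ for $|t-s|\le1$ and $\varphi\in C^\infty_c(\R^2)$;
\item[(A4)] $\sup_{t<\zeta_n}\big(V^n_t-w^n(t,\eps T_n)\big)\to0$ for every $\eps>0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lemG}
Under (A1) and (A2), $\int_0^{\zeta_n}q^n_s\,ds\le C\,T_n/\log T_n$, with $C$ depending only on $C_0$. If (A4) holds too, if $t_n<\zeta_n$ tends to infinity and if $a_n$ is bounded, then $G^n_{a_n}(t_n)-V^n_{t_n}\to0$.
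\end{lemma}

\begin{proof}
Since $H(0,\theta)=0$, $H$ is bounded. So \eqref{volterra} with $a=1$ gives $\int_0^tq_s(1+t-s)^{-1}ds\le C$. Integrating in $t$ yields $\int_0^\zeta q_s\log(1+\zeta-s)\,ds\le CT$. On the remaining range $s\ge\zeta-\sqrt T$ we use $q_s\le2C_0$, and the first claim follows.

Now take $a=\eps T_n$ in \eqref{volterra}, with $\eps\le1$. The integral and $E_a$ tend to $0$, so $G_{\eps T_n}(t_n)-V_{t_n}\to0$ by (A4). Moreover
$$|G_{\eps T_n}(t_n)-G_{a_n}(t_n)|\le V_0-w(0,t_n)+C_0\eps^{1/3},$$
and $V_0-w(0,t_n)\to0$ by (A1). It remains to let $\eps\to0$.
\end{proof}

\subsection{The martingale part.}

\begin{proposition}\label{propadm}
Assume \eqref{hyp}, and let $A,\eta>0$. There are events $\Omega_N$, of probability at least $1-\eta$ for large $N$, such that for every choice of $\omega_N\in\Omega_N$ the paths $(\mu^N_t(\omega_N))_{t<\zeta_N\wedge AT_N}$ form an admissible sequence.
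\end{proposition}

\begin{proof}
We take $T=AT_N$ as the horizon in Definition \ref{defadm}. Thus $T\le AN$ and $T|4-\chi|\le A$.
\smallskip

\emph{Condition (A1).} On $[0,\zeta\wedge T)$, $V_t$ is dominated by the nonnegative local martingale $V_0+A+M_t(|x|^2)$. So there is $C_1$ such that $\sigma=\zeta\wedge T\wedge\inf\{t:V_t>C_1\}$ equals $\zeta\wedge T$ with probability at least $1-\eta/4$. All integrals below are stopped at $\sigma$. By \eqref{hyp}, there is a deterministic sequence tending to $0$ which bounds $\W_2(\mu_0^N,\mu_0)$ with probability tending to $1$.
\smallskip

\emph{Condition (A2).} Put $\psi_a=0$ for $a\le0$. By \eqref{ito}, $H(t,\theta)$ is the sum of
$$H_1(t,\theta)=\int_0^tdM_s(\psi_{\theta-s})\quad\text{and}\quad H_2(t,\theta)=(4-\chi)\int_0^t\J(\mu_s,\psi_{\theta-s})\,ds .$$
Both are defined on $[0,2T]^2$. For $a>a'$, let $\lambda(a,a')=\min(1,(a-a')/a')$ if $a'>0$, let $\lambda(a,a')=1$ if $a'\le0<a$, and let $\lambda(a,a')=0$ if $a\le0$. Then
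$$|\nabla\psi_a(x)-\nabla\psi_{a'}(x)|\le2|x|\,\lambda(a,a'),\qquad\|D^2\psi_a-D^2\psi_{a'}\|_\infty\le C\lambda(a,a').$$
For $\theta-\theta'=r>0$ we have
$$\int_0^{2T}\lambda(\theta-s,\theta'-s)^2ds\le3r,\qquad\int_0^{2T}\lambda(\theta-s,\theta'-s)\,ds\le Cr\Big(1+\log\frac{2T}r\Big).$$
Also $|\nabla\psi_a|\le2|x|$ and $\|D^2\psi_a\|_\infty\le C$. It follows that $H_2$ satisfies (A2) with a deterministic constant. By \eqref{bracket} and the Burkholder-Davis-Gundy inequality, for every $m\ge2$,
$$\E|H_1(t,\theta)-H_1(t',\theta')|^m\le C_m\big((|t-t'|+|\theta-\theta'|)/T\big)^{m/2}.$$
Kolmogorov's criterion, in the variables $(t/T,\theta/T)$, gives (A2) with probability at least $1-\eta/4$ if $C_0$ is large. Let $\Omega'_N$ be the event where the bounds obtained so far hold.
\smallskip

\emph{Condition (A3).} Let $\Xi(\xi)$ be the supremum of $|D(s,t;e^{i\xi\cdot x})|$ over $s\le t<\sigma$ with $t-s\le1$. Cover $[0,T]$ by the intervals $[k,k+2]$, $k\in\mathbb N$, and use the Burkholder-Davis-Gundy inequality of order $8$ on each of them. This gives
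$$\E\,\Xi(\xi)\le C|\xi|\,T^{1/8}N^{-1/2}+C|\xi|^2/T\le C(1+|\xi|)^2\,T^{-3/8}.$$
The quantity $D$ is defined pathwise and is linear in $\varphi$. By Fourier inversion,
$$|D(s,t;\varphi)|\le C\|\varphi\|_{W^{5,1}}\int\Xi(\xi)(1+|\xi|)^{-5}d\xi .$$
By Markov's inequality, (A3) holds with probability tending to $1$.
\smallskip

\emph{Condition (A4).} Fix $\eps>0$. Let $a=\eps T$, $\varphi=|x|^2-\psi_a$ and $Y_t=\<\mu_t,\varphi\>\ge0$. We have $\partial_aw\ge0$ and $|D^2\varphi(x)|\le2|x|^2/a$. By Lemma \ref{lemdrift}, the drift of $Y$ is therefore at most
$$b_t=q_t/a+2(C_1/a)^{3/2}+2C_1|4-\chi|/a .$$
By Lemma \ref{lemG} and (A1), there is a deterministic sequence $\gamma_N\to0$ such that $Y_0+\int_0^\sigma b_s\,ds\le\gamma_N$ on $\Omega'_N$. Stop when $Y_0+\int_0^tb_s\,ds$ exceeds $\gamma_N$. Until then, $Y_t$ is dominated by the nonnegative martingale $\gamma_N+M_t(\varphi)$. Hence
$$\P\Big(\Omega'_N\cap\big\{\sup_{t<\sigma}Y_t>\sqrt{\gamma_N}\big\}\Big)\le\sqrt{\gamma_N}.$$
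A diagonal argument provides $\eps_N\to0$ such that $\sup_t(V_t-w(t,\eps_NT))\le\eps_N$ on $\Omega'_N$, outside an event of vanishing probability. As $w$ increases with $a$, this gives (A4).
\end{proof}

The rest of the proof of Theorem \ref{thmmain} is deterministic.

\section{\bf Limit flows.}\label{seclim}

Limits of rescaled empirical measures could a priori have atoms, and $h_\varphi$ is discontinuous on the diagonal. We therefore let $h^\pm_\varphi$ be equal to $h_\varphi$ off the diagonal, and put $h^\pm_\varphi(x,x)=\pm|\lambda_1-\lambda_2|$, where $\lambda_1,\lambda_2$ are the eigenvalues of $D^2\varphi(x)$. Then $h^-_\varphi\le h_\varphi\le h^+_\varphi$. The function $h^+_\varphi$ is upper semicontinuous and $h^-_\varphi$ is lower semicontinuous.

\begin{definition}\label{deflim}
A limit flow is a weakly continuous path $(\nu_t)_{t\le0}$ of probability measures such that, for $\varphi\in C^\infty_c(\R^2)$ and $s\le t\le0$,
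$$\int_s^t\!\!\iint h^-_\varphi\,d\nu_r\,d\nu_r\,dr\le\<\nu_t-\nu_s,\varphi\>\le\int_s^t\!\!\iint h^+_\varphi\,d\nu_r\,d\nu_r\,dr .$$
\end{definition}

By semicontinuity, this class is closed under locally uniform weak convergence. It is also stable under translations and backward time shifts. The inequalities extend by approximation to Schwartz functions depending smoothly on time. They imply
\begin{equation}\label{lip}
|\<\nu_t-\nu_s,\varphi\>|\le4\|D^2\varphi\|_\infty|t-s| .
\end{equation}

\subsection{Regularity.}

\begin{lemma}\label{lematom}
Let $\nu$ be a limit flow. For each $t$, either $\nu_t$ is a Dirac mass or it has no atom. If $\nu_s=\delta_0$, then $\nu_t=\delta_0$ for all $t\ge s$.
\end{lemma}

\begin{proof}
Let $B_r$ be the open ball of radius $r$ around $0$. Take $\varphi\ge0$ smooth, supported in $B_2$ and equal to $|x|^2$ on $B_1$, and let $\varphi_r=r^2\varphi(\cdot/r)$. The functions $h^\pm_{\varphi_r}$ are bounded uniformly in $r$ and vanish on $B_r\times B_r$. If $\nu_s=\delta_0$, then $\<\nu_t,\varphi_r\>\le C\int_s^t\nu_{t'}(B_r^c)\,dt'$, which tends to $0$ as $r\to\infty$. This proves the second claim.

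For the first one, suppose that $\nu_0(\{0\})=\alpha\in(0,1)$. If $|x|<r$ and $|y|>10r$, then $h_{\varphi_r}(x,y)\ge2-4/9\ge1$. If both points have norm larger than $10r$, then $h^-_{\varphi_r}=0$. Hence
$$\iint h^-_{\varphi_r}d\nu_t\,d\nu_t\ge2\nu_t(B_r)\,\nu_t(|y|>10r)-C\nu_t(r\le|y|\le10r).$$
Apply \eqref{lip} to cut-off functions at scale $r$. For $t\in[-\eps r^2,0]$ we get $\nu_t(B_r)\ge\alpha-C\eps$ and $\nu_t(|y|\le10r)\le\nu_0(B_{20r})+C\eps$. So for $\eps$ small and all small $r$, the double integral is at least $\alpha(1-\alpha)$ on this time interval. It follows that $\<\nu_0,\varphi_r\>\ge\eps r^2\alpha(1-\alpha)$. But $\<\nu_0,\varphi_r\>\le Cr^2\nu_0(B_{2r}\setminus\{0\})=o(r^2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lemreg}
There is $\eps_0>0$ with the following property. If $\nu$ is a limit flow and $\sup_x\nu_0(B(x,2r_0))\le\eps_0$, then $\nu_t$ has a density bounded by $C$ for $t\in[-\tau,0]$, where $\tau>0$ and $C$ depend only on $r_0$.
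\end{lemma}

\begin{proof}
Let $g_s$ be the kernel of $e^{s\Delta}$, and set
$$m(t,s)=\|g_s*\nu_t\|_\infty\le\frac1{4\pi s},\qquad\omega(t,s)=\sup_x\int\min\Big(1,\frac{\sqrt s}{|x-y|}\Big)\nu_t(dy).$$
Use the bound on $D^2g_s$ when $|x-y|\le\sqrt s$, and the bound on $\nabla g_s$ otherwise. This gives
$$|j_{g_s}(x,y)|\le\frac Cs\,\big(g_{2s}(x)+g_{2s}(y)\big)\min\Big(1,\frac{\sqrt s}{|x-y|}\Big).$$
The same bound holds on the diagonal for the eigenvalues of $D^2g_s$. We test the flow against $g_{s+t-t'}(\cdot-x_0)$, for $t'\in[t_0,t]$. The time derivative cancels the Laplacian, and $m$ is nonincreasing in its second variable. We obtain
$$m(t,s)\le m(t_0,s+t-t_0)+C_2\int_{t_0}^t\frac{(m\,\omega)(t',s+t-t')}{s+t-t'}\,dt',$$
with $C_2$ universal. We apply Gronwall's lemma along the lines where $s+t$ is constant:
\begin{equation}\label{gron}
m(t,s)\le\frac1{4\pi(t-t_0)}\exp\Big(C_2\int_{t_0}^t\frac{\omega(t',s+t-t')}{s+t-t'}\,dt'\Big).
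\end{equation}
By \eqref{lip}, $\omega(t,s)\le\eps_0+C|t|/r_0^2+\sqrt s/r_0$. Take $\eps_0=1/(8C_2)$, and choose $\tau$ so that $C_2\,\omega\le1/4$ for $|t|,s\le4\tau$.

With $t_0=-3\tau$, \eqref{gron} gives $m(t,s)\le Cs^{-1/4}$ for $t\in[-2\tau,0]$ and $s\le\tau$. For these $t$ we deduce $\nu_t(B(x,r))\le Cr^{3/2}$, and therefore $\omega(t,s)\le C\sqrt s$. With $t_0=-2\tau$, \eqref{gron} now gives $m(t,s)\le C$ for $t\in[-\tau,0]$ and $s\le\tau$. Let $s\to0$.
\end{proof}

In the situation of Lemma \ref{lemreg}, the density $\rho_t$ of $\nu_t$ is a bounded weak solution of \eqref{eqKS} with $\chi=4$, and the drift $K*\rho_t$ is bounded. By parabolic regularity, $\rho$ is smooth and positive on $[-\tau/2,0]\times\R^2$. Its derivatives there are bounded in terms of $r_0$.

\subsection{Rigidity.} Consider the free energy
$$F(\rho)=\int\rho\log\rho+2\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy .$$
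We use three classical facts.
\begin{itemize}
\item Along a bounded solution with a bounded first moment, $F(\rho_t)+\int_s^tI(\rho_r)dr\le F(\rho_s)$, where $I(\rho)=\int\rho\,|\nabla\log\rho+4K*\rho|^2$ (see \cite{BDP}).
\item A probability density with finite entropy and finite first moment satisfies $F(\rho)\ge F(U_1)$, and $F(U_v)=F(U_1)$ for all $v>0$. This is the logarithmic Hardy-Littlewood-Sobolev inequality \cite{CL}.
\item A smooth positive probability density with $-\Delta\log\rho=8\pi\rho$ is a translate of a bubble \cite{ChenLi}.
\end{itemize}

\begin{lemma}\label{lemrigid}
Let $\nu$ be a limit flow of centered measures with $\sup_t\<\nu_t,|x|^{7/4}\><\infty$. If $\Lambda(\nu_t)$ does not tend to $0$ as $t\to-\infty$, then there is $v>0$ such that $\nu_t=U_v$ for all $t$.
\end{lemma}

\begin{proof}
Take $t_k\to-\infty$ with $\Lambda(\nu_{t_k})\ge c>0$. By \eqref{lip} and the moment bound, we may assume that $\nu_{t_k+\cdot}$ converges to a limit flow $\bar\nu$. The measure $\bar\nu_0$ is centered and $\Lambda(\bar\nu_0)\ge c$, so it has no atom by Lemma \ref{lematom}. Thus Lemma \ref{lemreg} applies to $\nu_{t_k+\cdot}$ for large $k$, with the same $r_0$. The densities $\rho_{t_k+\cdot}$ then converge on $[-\tau/2,0]\times\R^2$, locally uniformly with their derivatives, to a positive density $\bar\rho$. They are uniformly bounded and have bounded moments, so $F(\rho_{t_k})\to F(\bar\rho_0)$.

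Let $t^*$ be the first time at which $\nu_t=\delta_0$, with $t^*=0$ if there is none. By Lemma \ref{lematom}, $t^*\geq t_k$ for all $k$, and $\nu_t$ has no atom for $t<t^*$. By Lemma \ref{lemreg}, the flow is a smooth solution on $(-\infty,t^*)$, bounded on compact time intervals.

So $F(\rho_t)$ is nonincreasing there, with the finite limit $F(\bar\rho_0)$ at $-\infty$. The integral of $I$ over $[t_k-\tau/2,t_k]$ therefore tends to $0$. By Fatou's lemma and continuity, $\nabla\log\bar\rho_0=-4K*\bar\rho_0$. Taking the divergence, we find $\bar\rho_0=U_v$ for some $v>0$.

Hence the limit of $F(\rho_t)$ at $-\infty$ is the minimum of $F$. It follows that $F(\rho_t)$ is constant and $I(\rho_t)=0$. So $\rho_t$ is stationary and equals $U_v$ for $t<t^*$. By continuity $\nu_{t^*}=U_v$, which forces $t^*=0$.
\end{proof}

\section{\bf Finding the scale.}\label{secscale}

\subsection{Inverting the Volterra equation.} Let $\kappa(t)=1/(1+t)$, and let $*$ denote convolution on $[0,\infty)$. The positivity in the next lemma comes from the log-convexity of $\kappa$, by the argument of de Bruijn and Erd\H{o}s \cite{dBE}.

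\begin{lemma}\label{lemren}
There is a continuous probability density $\varpi$ on $[0,\infty)$ such that $\kappa*\varpi=\kappa+\kappa'$. As $t\to\infty$, its tail satisfies
$$k(t):=\int_t^\infty\varpi(r)\,dr=\frac1{\log t}+O\Big(\frac1{\log^2t}\Big).$$
\end{lemma}

\begin{proof}
Let $\varpi$ solve the Volterra equation of the second kind $\varpi+\kappa'*\varpi=\kappa'+\kappa''$. Integrating it gives $\kappa*\varpi=\kappa+\kappa'$. Since $\kappa'=-\kappa^2$, these two equations combine into
$$\varpi(t)=\kappa(t)^3+\int_0^t\big(\kappa(t-s)-\kappa(t)\big)\kappa(t-s)\,\varpi(s)\,ds .$$
The kernel is nonnegative, so $\varpi$ has no first zero and is positive.

Define $k(t)=1-\int_0^t\varpi$. This function is decreasing. Differentiation shows that $\kappa+\kappa*k=1$, and hence $k(t)\log(1+t)\le1$. Using this bound and $k\le1$, we get for $t\ge2$
$$1=\kappa(2t)+\kappa*k(2t)\le\frac1t+k(t)\log(1+t)+\frac1t\int_0^t\max(k(s),0)\,ds\le k(t)\log(1+t)+\frac C{\log t}.$$
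This proves the expansion, and shows that $\varpi$ has mass $1$.
\end{proof}

Put $\varpi_a(r)=a^{-1}\varpi(r/a)$. For bounded measurable $q$, Lemma \ref{lemren} gives the inversion formula
\begin{equation}\label{inv}
f(t)=\int_0^t\frac{q_{t-r}}{a+r}\,dr\quad\Longrightarrow\quad q=af'+f-\varpi_a*f\quad\text{a.e.}
\end{equation}
It also gives $k(r)-k(2r)\le C/\log^2(2+r)$. Summing over dyadic intervals, we get for $L\ge2$
\begin{equation}\label{tail}
\int_0^Lr^{1/3}\varpi_a(r)\,dr\le C_a\frac{L^{1/3}}{\log^2L},\qquad\int_{L/8}^L\varpi_a(r)\,dr\le\frac{C_a}{\log^2L}.
\end{equation}

\subsection{Zooming in on the cluster.}

\begin{proposition}\label{propzoom}
Consider an admissible sequence, times $t_n<\zeta_n$ with $t_n\to\infty$, and scales $\ell_n$. Assume that for some constant $C$,
$$\frac1{\log t_n}\le\ell_n\le C,\qquad\sup_{t_n/2\le s\le t_n}\Lambda^n_s\le C\ell_n,\qquad\frac{V^n_{t_n}}{\ell_n\log t_n}\to\beta .$$
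Then $(\mu^n_{t_n})^{[\ell_n]}\to U_\beta$ for $\W_p$, for every $p\in[1,2)$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. We replace $\mu^n_t$ by $(\mu^n_{\ell_nt})^{[\ell_n]}$, keep the same notation, and drop the index $n$. The quantities $V,\Lambda,q,w,H$ are divided by $\ell_n$, and \eqref{volterra} keeps its form. The final time becomes $L=t_n/\ell_n$, and $\log L\sim\log t_n$. In the new units,
\begin{equation}\label{scaled}
\Lambda_t\le V_t\le C\log L\ \text{ on }[0,L],\qquad\Lambda_t\le C\ \text{ on }[L/2,L].
\end{equation}
Splitting the integral that bounds $E_a$ at $r=L/4$, we get
\begin{equation}\label{Ebound}
|E_a|\le Ca^{-1/2}+o(1)\ \text{ on }[3L/4,L],\qquad|E_a|\le Ca^{-1/2}(\log L)^{3/2}\ \text{ on }[0,L].
\end{equation}
By concavity, $0\le\partial_aw(0,a)\le V_0/a$. Together with (A2), this gives
\begin{equation}\label{Gbound}
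|G_a(t)-G_{a'}(t')|\le C\log L\,\Big(\frac{|t-t'|+|a-a'|}L\Big)^{1/3}
\end{equation}
for $t\in[3L/4,L]$, $t'\in[0,L]$ and $a,a'\in(0,L]$. Here $C$ does not depend on $a,a'$. Finally, Lemma \ref{lemG} shows that $G_a(L)/\log L\to\beta$ for each fixed $a$.
\smallskip

\emph{Step 1: compactness.} We claim that
\begin{equation}\label{logtail}
w(t,b)\le C(1+\log b)\qquad\text{for }t\in[3L/4,L]\text{ and }b\ge1 .
\end{equation}
For $b\ge\sqrt L$ this follows from $w\le V\le C\log L$. For $b\le\sqrt L$, subtract \eqref{volterra} with $a=1$ from \eqref{volterra} with $a=b$. By \eqref{Ebound} and \eqref{Gbound},
$$w(t,b)\le C+\int_0^tq_{t-r}\Big(\frac1{1+r}-\frac1{b+r}\Big)dr .$$
By \eqref{scaled}, the range $r\le L/4$ contributes at most $C\log b$, and the range $r>L/4$ at most $Cb\log L/L$. This proves the claim.

It follows that $\mu_t(|x|^2>b)\le C(1+\log b)/b$. So each moment of order $p<2$ is bounded on $[3L/4,L]$, uniformly in $n$.

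For $\varphi\in C_c^\infty$, the $W^{5,1}$ norm of $\varphi(\cdot/\sqrt{\ell_n})$ is $O((\log T_n)^{3/2})$. By (A3), $D(L+s,L+t;\varphi)\to0$ uniformly for $s,t\le0$ in a bounded set. By the Arzel\`a-Ascoli theorem, we may assume that $\mu_{L+t}\to\nu_t$, locally uniformly in $t\le0$, for every $\W_p$ with $p<2$. By semicontinuity of $h^\pm_\varphi$, $\nu$ is a limit flow. It is centered, and its moments of order $7/4$ are bounded.

We may also assume that $q_{L+t}\mathbf 1_{t\ge-L/4}$ converges weakly-$*$ in $L^\infty(-\infty,0)$ to a function $\bar q$. It satisfies $0\le\bar q_t\le2\Lambda(\nu_t)$.
\smallskip

\emph{Step 2: the limit equation.} Fix $a>0$ and let $z=w(\cdot,a)-E_a$. By \eqref{volterra} and \eqref{inv}, on $[0,L]$,
$$q=\big(aG_a'+G_a-\varpi_a*G_a\big)-\big(az'+z-\varpi_a*z\big),$$
with derivatives in the sense of distributions. We pass to the limit at times $t$ within a bounded distance of $L$.

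By \eqref{Gbound}, $G_a(t)-G_a(L)\to0$, so $G_a'\to0$ as a distribution. Next,
$$(G_a-\varpi_a*G_a)(t)=k(t/a)\,G_a(t)+\int_0^t\big(G_a(t)-G_a(t-r)\big)\varpi_a(r)\,dr .$$
The first term tends to $\beta$ by Lemma \ref{lemren}. The second is $O(1/\log L)$ by \eqref{Gbound} and \eqref{tail}.

By \eqref{Ebound} and $0\le w(\cdot,a)\le4a$, the function $z$ is bounded on $[3L/4,L]$. Along a further subsequence, $z(L+t)\mathbf 1_{t\ge-L/4}$ converges weakly-$*$ to some $\bar z\in L^\infty(-\infty,0)$, and
\begin{equation}\label{zbar}
|\bar z(t)-\<\nu_t,\psi_a\>|\le Ca^{-1/2},
\end{equation}
with $C$ independent of $a$. On $[0,L]$ we have $|z|\le C_a(\log L)^{3/2}$. By \eqref{tail}, the range $r\ge L/8$ therefore contributes $O((\log L)^{-1/2})$ to $\varpi_a*z$. We arrive at
\begin{equation}\label{limit}
\bar q_t=\beta-a\bar z'(t)+\int_0^\infty\big(\bar z(t-r)-\bar z(t)\big)\varpi_a(r)\,dr\qquad\text{on }(-\infty,0).
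\end{equation}
In particular $\bar z$ is Lipschitz.

Average \eqref{limit} over $[-R,0]$. The mean of $\bar z(t-r)-\bar z(t)$ is at most $2\|\bar z\|_\infty\min(1,r/R)$ in absolute value. By dominated convergence,
\begin{equation}\label{mean}
\lim_{R\to\infty}\frac1R\int_{-R}^0\bar q_t\,dt=\beta .
\end{equation}

\emph{Step 3: identification.} Suppose first that $\Lambda(\nu_t)$ does not tend to $0$ as $t\to-\infty$. By Lemma \ref{lemrigid}, $\nu_t=U_v$ for all $t$, with $v>0$. The function $d^2$ is continuous off the diagonal and bounded by $|x||y|$, so $\bar q_t=q(U_v)=v$. By \eqref{mean}, $v=\beta$.

Suppose now that $\Lambda(\nu_t)\to0$ as $t\to-\infty$. Then $\bar q_t\to0$, and $\beta=0$ by \eqref{mean}. Since $\bar q\ge0$, \eqref{limit} gives
$$a\bar z'(t)+\bar z(t)\le\int_0^\infty\bar z(t-r)\varpi_a(r)\,dr .$$
Integrating this inequality from $-\infty$, we get $\bar z(t)\le\E\,\bar z(t-\xi)$. Here $\xi>0$ is the sum of an exponential variable of mean $a$ and an independent variable with density $\varpi_a$. Iterating with independent copies of $\xi$ and using Fatou's lemma, we obtain $\bar z(0)\le\limsup_{t\to-\infty}\bar z(t)$.

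As $\<\nu_t,\psi_a\>\to0$ when $t\to-\infty$, \eqref{zbar} yields $\<\nu_0,\psi_a\>\le2Ca^{-1/2}$. This holds for every $a$, and $\psi_a$ increases to $|x|^2$. Hence $\nu_0=\delta_0=U_\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}.} Consider an admissible sequence. We first show that
$$m_n=\sup_{t<\zeta_n}\Lambda^n_t\log(2+t)$$
is bounded. Each $m_n$ is finite. Suppose that $m_n\to\infty$ along a subsequence. Choose $t_n$ with $\Lambda^n_{t_n}\log(2+t_n)\ge m_n/2$, and put $\ell_n=\Lambda^n_{t_n}\le C_0$. Then $t_n\to\infty$, $\ell_n\log t_n\to\infty$, and $\Lambda^n_s\le4\ell_n$ on $[t_n/2,t_n]$. Proposition \ref{propzoom} applies with $\beta=0$, so $(\mu^n_{t_n})^{[\ell_n]}\to\delta_0$ for $\W_{3/2}$. This is absurd, since $\Lambda$ equals $1$ on each of these measures.

Now let $t_n<\zeta_n$ be any sequence tending to infinity. As $m_n$ is bounded, Proposition \ref{propzoom} applies with $\ell_n=1/\log t_n$, along every subsequence on which $V^n_{t_n}$ converges. By scaling, $\W_p(U_v,U_{v'})\le C_p|\sqrt v-\sqrt{v'}|$. We have therefore proved the following.

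\begin{theorem}\label{thmdet}
For every admissible sequence, every $p\in[1,2)$ and every sequence $t_n\to\infty$,
$$\sup_{t_n\le t<\zeta_n}\W_p\big((\mu^n_t)^{[1/\log t]},U_{V^n_t}\big)\longrightarrow0 .$$
\end{theorem}

Apply this to arbitrary points $\omega_N$ of the events $\Omega_N$ of Proposition \ref{propadm}. The supremum in \eqref{eqmain} then tends to $0$ uniformly on $\Omega_N$. Since $\eta$ is arbitrary, Theorem \ref{thmmain} follows. \qed

\begin{remark}\label{rempde}
Let $\rho$ be as in Theorem \ref{thmBC}. Its restrictions to $[0,T_n)$ form an admissible sequence, for any $T_n\to\infty$. Indeed the variance is constant and $D=H=0$, while (A4) follows from the drift bound in the proof of Proposition \ref{propadm}, with no martingale. Hence $\W_p(\rho_t^{[1/\log t]},U_{v_0})\to0$. This recovers the profile and the scale found in \cite{BC}, though not the strong norms and the rates obtained there. \hfill$\diamondsuit$
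\end{remark}

\subsection{Proof of Theorem \ref{thmcor}.} Enlarging the probability space, we extend $V$ beyond $\zeta_N$ so that $V_{Ns/2}$ is a squared Bessel process of dimension $\delta_N$ for all $s\ge0$. If $\chi_N<4$, then $\zeta_N=\infty$ \cite[Proposition 3]{FT}.

Assume that $\chi_N\ge4$. For $N>3\chi_N/2$, the main theorem of \cite{FT} states that $\zeta_N<\infty$, that $X_{\zeta_N-}$ exists, and that this configuration contains a cluster of $\lceil4N/\chi_N\rceil$ particles. Thus $\mu^N_{\zeta_N-}$ has an atom of mass at least $4/\chi_N$, which tends to $1$.

Let $\tau_N$ be the hitting time of $0$ by $V$. Then $\zeta_N\le\tau_N$. Moreover $\tau_N$ has the law of $NV_0/(4\Gamma_N)$, where $\Gamma_N$ is a Gamma variable of parameter $1-\delta_N/2$, independent of $V_0$. In particular $\tau_N/T_N$ is tight. The first item now follows from Theorem \ref{thmmain}.
\smallskip

Still for $\chi_N\geq4$, we claim that
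\begin{equation}\label{Vzeta}
V_{\zeta_N-}\to0\quad\text{in probability}.
\end{equation}
By tightness and Proposition \ref{propadm}, it suffices to prove this along an admissible sequence of paths which run up to their explosion times. The measures $\mu^N_{\zeta_N-}$ are centered, have bounded variance, and have an atom of mass tending to $1$. So they converge weakly to $\delta_0$.

If $\zeta_N$ stayed bounded along a subsequence, \eqref{volterra} and (A2) would give, for $a\ge1$,
$$\<\mu^N_{\zeta_N-},\psi_a\>\ge\<\mu_0,\psi_a\>-C/a-o(1).$$
For large $a$ this contradicts $v_0>0$. Hence $\zeta_N\to\infty$, and Theorem \ref{thmdet} applies as $t\uparrow\zeta_N$. If $v$ is a limit point of $V_{\zeta_N-}$, then $U_v$ is a limit of measures having an atom of mass tending to $1$. So $v=0$, which proves \eqref{Vzeta}.
\smallskip

Let $\eps\in(0,v_0)$. By \eqref{Vzeta}, with probability tending to $1$, $\zeta_N$ lies between the hitting time of $\eps$ by $V$ and $\tau_N$. The time needed by $V$ to go from $\eps$ to $0$ has the law of $N\eps/(4\Gamma_N)$. Since $\eps$ is arbitrary, $(\tau_N-\zeta_N)/T_N\to0$ in probability. The third item follows from the law of $\tau_N$. When $\delta_N\to-\infty$ we use that $4\Gamma_N/(N(\chi_N-4))\to1$ in probability.

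For the second item, note that $T_N\ge cN$ for some $c>0$, and that $\log(Ns/2)/\log N\to1$ locally uniformly in $s>0$. By Theorem \ref{thmmain}, $(\mu^N_{Ns/2})^{[1/\log N]}$ is uniformly close to $U_{V_{Ns/2}}$ before $\zeta_N$. This remains true after $\zeta_N$. Indeed, when $\chi_N\ge4$, $V$ is a nonnegative supermartingale, so it stays small after $\zeta_N$ by \eqref{Vzeta}. Finally, $(V_{Ns/2})_{s\ge0}$ converges in law to $Z$.

For the last item, let $\chi_N=4$ and $t'_N=o(N)$. With probability tending to $1$ we have $\zeta_N>t'_N$, and $\sup_{t\le t'_N}|V_t-v_0|\to0$ in probability. The first assertion then follows from Theorem \ref{thmmain} and Remark \ref{rempde}. The second follows from the second item and the same remark, since $\P(Z_s=v_0)=0$ for $s>0$. \qed

\begin{thebibliography}{99}

\bibitem{BCM} A. Blanchet, J. A. Carrillo and N. Masmoudi. Infinite time aggregation for the critical Patlak-Keller-Segel model in $\R^2$. \emph{Comm. Pure Appl. Math.} 61 (2008).

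\bibitem{BDP} A. Blanchet, J. Dolbeault and B. Perthame. Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions. \emph{Electron. J. Differential Equations} (2006), no. 44.

\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.} 172 (2023).

\bibitem{dBE} N. G. de Bruijn and P. Erd\H{o}s. On a recursion formula and on some Tauberian theorems. \emph{J. Research Nat. Bur. Standards} 50 (1953).

\bibitem{BC} F. Buseghin and C. Collot. Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass. arXiv:2606.20866.

\bibitem{CL} E. Carlen and M. Loss. Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$. \emph{Geom. Funct. Anal.} 2 (1992).

\bibitem{CP} P. Cattiaux and L. P\'ed\`eches. The 2-D stochastic Keller-Segel particle model: existence and uniqueness. \emph{ALEA} 13 (2016).

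\bibitem{CS} P.-H. Chavanis and C. Sire. Virial theorem and dynamical evolution of self-gravitating Brownian particles in an unbounded domain. I. Overdamped models. \emph{Phys. Rev. E} 73 (2006).

\bibitem{ChenLi} W. Chen and C. Li. Classification of solutions of some nonlinear elliptic equations. \emph{Duke Math. J.} 63 (1991).

\bibitem{DdP} J. D\'avila, M. del Pino, J. Dolbeault, M. Musso and J. Wei. Existence and stability of infinite time blow-up in the Keller-Segel system. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{DS} J. Dolbeault and C. Schmeiser. The two-dimensional Keller-Segel model after blow-up. \emph{Discrete Contin. Dyn. Syst.} 25 (2009).

\bibitem{Fat} I. Fatkullin. A study of blow-ups in the Keller-Segel model of chemotaxis. arXiv:1006.4978.

\bibitem{FJ} N. Fournier and B. Jourdain. Stochastic particle approximation of the Keller-Segel equation and two-dimensional generalization of Bessel processes. \emph{Ann. Appl. Probab.} 27 (2017).

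\bibitem{FT} N. Fournier and Y. Tardy. Collisions of the supercritical Keller-Segel particle system. arXiv:2110.08490.

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda. \emph{Dirichlet forms and symmetric Markov processes}. Second edition, de Gruyter, 2011.

\bibitem{GM} T.-E. Ghoul and N. Masmoudi. Minimal mass blowup solutions for the Patlak-Keller-Segel equation. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{GS} B. Gidas and J. Spruck. A priori bounds for positive solutions of nonlinear elliptic equations. \emph{Comm. Partial Differential Equations} 6 (1981).

\bibitem{GY} A. G\"oing-Jaeschke and M. Yor. A survey and some generalizations of Bessel processes. \emph{Bernoulli} 9 (2003).

\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous martingales and Brownian motion}. Third edition, Springer, 1999.

\bibitem{Suz} T. Suzuki. \emph{Free energy and self-interacting particles}. Birkh\"auser, 2005.

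\bibitem{T1} Y. Tardy. Weak convergence of the empirical measure for the Keller-Segel model in both subcritical and critical cases. arXiv:2205.04968.

\bibitem{T2} Y. Tardy. Existence, uniqueness, Feller property and Dirichlet form of the Keller-Segel particle system up to blow up. arXiv:2611.08207.

\end{thebibliography}

\end{document}
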